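\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\pf}{\noindent\emph{Proof: }}

\begin{document}
\title{Unbounded Sobolev norms for smooth, autonomous, nonlinear Schr\"odinger equations on Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} We construct a smooth, uniformly convex $F:\C\to\R$, quadratic outside an annulus, for which $iu_t+u_{xx}=\nabla F(u)$ has Schwartz solutions on the line that are bounded in $H^1$ and tend to infinity in $H^s$ for every $s>1$. This happens for all even data near a fixed profile. We also construct phase invariant systems on $\R^d$, $d\geq1$, with solutions that grow faster than any prescribed subpolynomial function.

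\section{Introduction}
Consider the Hamiltonian initial value problem
\begin{equation}\label{nls}
iu_t+\Delta u=\nabla F(u),\qquad u(0,x)=u_0(x),
\end{equation}
where $u(t):\R^d\to\C^m$, $F:\C^m\to\R$ is smooth, and the gradient is taken with respect to $\langle z,w\rangle=\mathrm{Re}\,z\cdot\bar w$. Schwartz solutions conserve the energy
\begin{equation}
E(u)=\int\tfrac12|\nabla u|^2+F(u)\,dx.
\end{equation}
We call $F$ \emph{phase invariant} if $F(e^{i\vartheta}z)=F(z)$ for all $\vartheta$. In that case $\int|u|^2dx$ is conserved as well. These laws often bound the $H^1$ norm. Higher norms are known to be bounded when the equation is integrable or when its solutions scatter.

\begin{theorem}
Let $m=1$ and let $u_0$ be Schwartz. Suppose that $d=1$ and $\nabla F(u)=\pm|u|^2u$, or that $\nabla F(u)=|u|^{2k}u$ is mass supercritical and energy subcritical, with $k$ an integer. Then $\sup_t\|u(t)\|_{H^s}<\infty$ for all $s$.
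\end{theorem}

\pf See \cite{FT} for the first case. The second follows from the spacetime bounds of \cite{GV}, \cite{Nak} by persistence of regularity. $\Box$\medskip

For other equations on $\R^d$ there are upper bounds that grow polynomially in time; see \cite{B1}, \cite{St}, \cite{CDKS}, \cite{So}, \cite{KRS}. They leave open whether any growth takes place.

\begin{question}\label{q}
Suppose $F$ is smooth and of subcritical growth. Is a smooth solution of \eqref{nls} on $\R^d$ that is bounded in $H^1$ also bounded in every $H^s$?
\end{question}

Bourgain \cite{B3} raised the problem of unbounded Sobolev norms in the periodic setting. For the cubic equation, arbitrarily large finite growth on $\mathbf T^2$ was found in \cite{CKSTT}, unbounded orbits on $\R\times\mathbf T^2$ in \cite{HPTV}, and unbounded orbits on $\mathbf T^2$ in the recent preprint \cite{Ch}. These constructions rely on periodic directions, which keep waves together. On Euclidean space, growth is known for the nonlocal Calogero--Moser derivative equation \cite{GL}, and through concentration for the energy critical equation \cite{OP}. We are not aware of an earlier example in the setting of question \ref{q}. We show that the answer is no, already for a scalar equation on the line.

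\begin{theorem}\label{t1}
Let $d=m=1$. There are a real $H\in C_0^\infty(\C\setminus\{0\})$ with $|\nabla^2H|\leq\frac12$, an even Schwartz function $Q$, and $\epsilon>0$ with the following property. Let $F(z)=\frac12|z|^2+H(z)$, and let $u_0$ be an even Schwartz function with
\begin{equation}\label{data}
\|u_0-Q\|_{H^1}+\|\langle x\rangle(u_0-Q)\|_{L^1}<\epsilon.
\end{equation}
Then the solution of \eqref{nls} is global and bounded in $H^1$, and
\[
\lim_{t\to\infty}\|u(t)\|_{H^s(\R)}=\infty\qquad\text{for every }s>1.
\]
\end{theorem}

Here $E(u)\sim\|u\|_{H^1}^2$, so global existence, the $H^1$ bound and persistence of the Schwartz class are standard. The function $F$ is not phase invariant. For systems we can keep phase invariance, and hence mass conservation and Galilean invariance, and we can also prescribe a rate.

\begin{theorem}\label{t2}
Let $d\geq1$ and let $h:[0,\infty)\to[1,\infty)$ be nondecreasing, with $\log h(t)=o(\log t)$. There are $m=m(d)$, a phase invariant $F\in C_0^\infty(\C^m\setminus\{0\})$, and a solution $u\in C^\infty([0,\infty);\mathcal S(\R^d))$ of \eqref{nls}, bounded in $H^1$, such that
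\[
\lim_{t\to\infty}h(t)^{-1}\|u(t)\|_{H^s(\R^d)}=\infty\qquad\text{for every }s>1.
\]
\end{theorem}

\noindent\textbf{Remark:} Our functions $F$ are not analytic. We do not settle question \ref{q} for polynomial $F$, or for $F$ that is both scalar and phase invariant.\medskip

\noindent\textbf{Outline of the Proof.} For theorem \ref{t1} we begin with a stable solitary wave. We add to $F$ terms $\chi_k(|z|)\cos(n_k\arg z)$, with $n_k\to\infty$, where $\chi_k$ is very small and vanishes below a height $b_k$. The heights $b_k$ decrease. As long as the peak of the wave exceeds $b_k$, the $k$-th term forces it to radiate at frequency $\sim n_k^{1/2}$. The peak therefore sinks below every $b_k$. Between consecutive heights the wave loses energy $\sim2^{-k}$. Local decay shows that almost none of this energy goes to low frequencies. The proof occupies \S\S2--5.

Radiation damping of this kind goes back to \cite{Si}, \cite{BP}, \cite{SW}, and the modulation method to \cite{W}. Successive weak resonant perturbations were used in \cite{B2} to produce growth for linear equations with time dependent potentials.

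For theorem \ref{t2} we first write down a field that radiates at increasing frequencies (\S6). We then add components until it solves an equation of the form \eqref{nls} (\S7). The strategy of choosing the solution before $F$, with the help of the Nash embedding theorem, is due to Tao \cite{T}, who used it for supercritical blowup.

\section{Function spaces and linear estimates}
In \S\S2--5 all functions of $x\in\R$ on which operators act are even, and $(f,g)=\mathrm{Re}\int f\bar g\,dx$. Let
\[
\|f\|_X=\|\langle x\rangle^{-1}f\|_{L^\infty},\qquad\|f\|_Y=\|\langle x\rangle f\|_{L^1}.
\]
Fix an even $\phi\in C_0^\infty(-2,2)$ with $0\leq\phi\leq1$ and $\phi=1$ on $[-1,1]$. Let $P_{\leq N}$ have symbol $\phi(\xi/N)$, and let $P_{>N}=1-P_{\leq N}$, $P_N=P_{\leq2N}-P_{\leq N}$.

For small $\omega>0$ let $q_\omega$ be the positive, even, decaying solution of
\[
q''=\omega q-q^3+q^5.
\]
Its peak $p(\omega)=q_\omega(0)$ satisfies $\omega=p^2/2-p^4/3$. One has $p'(\omega)>0$ and $(q_\omega,\partial_\omega q_\omega)>0$. At $\omega=\omega_0$ write $q=q_{\omega_0}$ and define the real linear operators
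\[
\mathcal L\eta=(-\partial_x^2+\omega_0)\eta+(5q^4-3q^2)\,\mathrm{Re}\,\eta+i(q^4-q^2)\,\mathrm{Im}\,\eta,
\]
\[
P_d\eta=\frac{(\eta,q)\,\partial_\omega q+(\eta,i\partial_\omega q)\,iq}{(q,\partial_\omega q)},\qquad P_c=1-P_d.
\]
Thus $P_d$ is the spectral projection onto the even generalized kernel of $-i\mathcal L$.

\begin{theorem}\label{spec}
If $\omega_0$ is small, then $-i\mathcal L$ has no nonzero eigenvalue, and the endpoints $\pm i\omega_0$ of its essential spectrum are not resonances.
\end{theorem}

\pf See \cite{Ri}, which extends \cite{M} and includes the statement on resonances. $\Box$\medskip

Fix a nonzero, even $W\in C_0^\infty(\R)$ with $W\geq0$. The operator $L=-\partial_x^2+W$ has no eigenvalues and no resonance at zero.

\begin{theorem}\label{decay}
For $t>0$,
\[
\|e^{-it\mathcal L}P_cf\|_X+\|e^{-itL}f\|_X\lesssim t^{-1/2}(1+t)^{-1}\|f\|_Y.
\]
\end{theorem}

\pf For $\mathcal L$ see \cite[\S\S7--8]{KS}. The spectral hypotheses there follow from theorem \ref{spec} and $(q,\partial_\omega q)\neq0$. For $L$ see \cite{GS}, \cite{Sc}. $\Box$

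\begin{theorem}\label{smooth}
If $iv_t+v_{xx}=g$ on $[0,T]$ and $M\geq1$, then
\[
\|P_{>M}v\|_{L_x^\infty L_t^2}\lesssim M^{-1/2}\big(\|v(0)\|_{L^2}+\|g\|_{L_t^2Y}\big).
\]
\end{theorem}

\pf The smoothing estimates of \cite{KPV} give
\[
\|P_Nv\|_{L_x^\infty L_t^2}\lesssim N^{-1/2}\|v(0)\|_{L^2}+N^{-1}\|P_Ng\|_{L_x^1L_t^2}.
\]
For $N\geq1$, $\|P_Ng\|_{L_x^1L_t^2}\lesssim\|\langle x\rangle P_Ng\|_{L^2_{t,x}}\lesssim N^{1/2}\|g\|_{L_t^2Y}$. Sum over $N=2^jM$, $j\geq 0$. $\Box$\medskip

For $t_*\geq0$ and $\tau\geq1$ define the weight
\begin{equation}\label{weight}
w(t)=\min\big(1+(t-t_*)_+,\,\tau\big)^{1/4}.
\end{equation}
Then $w(0)=1$ and $w(t)\leq(1+t-t')^{1/4}w(t')$ for $t'\leq t$. The choice $\tau=1$ gives $w\equiv1$. The next lemma uses an argument of Beceanu \cite{Be}.

\begin{lemma}\label{lin}
There is $\mu_0>0$ with the following property. Suppose $\eta\in C([0,T];H^1)$ solves $i\eta_t=\mathcal L\eta+\mu(t)\eta+g$, where $\mu$ is real and continuous, $|\mu|\leq\mu_0$, and $g\in C([0,T];L^2\cap Y)$. Then, uniformly in $T,t_*,\tau$,
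\[
\|w\eta\|_{L_t^2X}\lesssim\|\eta(0)\|_{H^1\cap Y}+\|wg\|_{L_t^2Y}+\|wP_d\eta\|_{L_t^2X}.
\]
\end{lemma}

\pf Let $\mathcal A=-i\mathcal LP_c-P_d$. Then $\mathcal A=-i(L+\omega_0)+\mathcal B$, where $\mathcal B$ is bounded on $L^2$ and from $X$ to $Y$. The equation becomes
\[
\eta_t=-i(L+\omega_0+\mu)\eta+\mathcal B\eta+\tilde g,\qquad\tilde g=-ig-(i\mathcal L-1)P_d\eta.
\]
Let $K$ and $K_\mu$ be the forward Duhamel operators of $\mathcal A$ and of $-i(L+\omega_0+\mu(t))$. We have $e^{t\mathcal A}=e^{-it\mathcal L}P_c+e^{-t}P_d$, and $\mu$ only contributes a scalar phase to the kernel of $K_\mu$. By theorem \ref{decay} and Young's inequality, $K$ and $K_\mu$ are bounded from $w^{-1}L_t^2Y$ to $w^{-1}L_t^2X$. Between these spaces,
\begin{equation}\label{Kdiff}
\|K_\mu-K_0\|\lesssim\int_0^\infty\min(1,\mu_0t)\,t^{-1/2}(1+t)^{-3/4}dt,
\end{equation}
which tends to zero with $\mu_0$.

Duhamel's formula gives $K=K_0+K\mathcal BK_0$, so $(1+K\mathcal B)(1-K_0\mathcal B)=1$. It follows that
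\[
\eta=(1+K\mathcal B)\big[\eta^0+(K_\mu-K_0)\mathcal B\eta+K_\mu\tilde g\big],
\]
where $\eta^0(t)$ equals $e^{-itL}\eta(0)$ up to a phase. We bound $\|w\eta^0\|_{L_t^2X}$ by Sobolev embedding for $t\leq1$ and by theorem \ref{decay} for $t\geq1$. The middle term is absorbed using \eqref{Kdiff}. $\Box$

\section{The nonlinearity and the modulation equations}
We choose small constants in the order $c_1,\ \omega_0,\ c_0,\ \delta,\ n_1^{-1},\ \epsilon$, with $n_1$ an integer. Let
\[
F_0(z)=\Big(\frac{|z|^6}6-\frac{|z|^4}4\Big)\phi\Big(\frac{|z|}{c_1}\Big)\Big(1-\phi\Big(\frac{|z|}{c_0}\Big)\Big).
\]
Take $c_1$ so that $|\nabla^2F_0|\leq\frac14$ for all $c_0<c_1$. Take $\omega_0<10^{-3}$ so that theorem \ref{spec} holds and $p(\omega_0)<c_1/2$. We require $c_0<p(\omega_0)/4$.

For $\omega$ near $\omega_0$ let $Q_\omega$ be the even solution of
\[
Q''=\omega Q+\nabla F_0(Q),\qquad Q(0)=p(\omega).
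\]
It equals $q_\omega$ wherever $q_\omega\geq2c_0$. For $x>0$ it satisfies $(\log Q)'=-(\omega+2F_0(Q)/Q^2)^{1/2}$. The quotient $F_0(Q)/Q^2$ and its derivatives in $\log Q$ are $O(Q^2)$, uniformly in $c_0$. Hence $Q_\omega$ is positive and strictly decreasing in $|x|$, and it decays exponentially together with its derivatives in $x$ and $\omega$, uniformly in $c_0$. In theorem \ref{t1} we take $Q=Q_{\omega_0}$.

The operator $\mathcal M_\omega=-\partial_x^2+\omega+\nabla^2F_0(Q_\omega)$ is symmetric, and
\begin{equation}\label{kernel}
\mathcal M_\omega(iQ_\omega)=0,\qquad\mathcal M_\omega\partial_\omega Q_\omega=-Q_\omega.
\end{equation}
Suppose $|\omega-\omega_0|\leq2\delta$ and
\begin{equation}\label{orth}
(\eta,Q_\omega)=(\eta,i\partial_\omega Q_\omega)=0.
\end{equation}
By dominated convergence,
\begin{equation}\label{close}
\|(\mathcal M_\omega-\mathcal L-\omega+\omega_0)\eta\|_Y+\|P_d\eta\|_X\leq o(1)\|\eta\|_X\qquad\text{as }c_0,\delta\to0.
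\end{equation}
Fix $c_0$ so that, for all small $\delta$, these terms can be absorbed in lemma \ref{lin}. Fix $x_0$ so that $Q_\omega\leq c_0/2$ for $|x|\geq x_0$. Through \S5, implicit constants may depend on $c_1,\omega_0,c_0$, but not on $\delta,n_1,\epsilon$, or on $k$ and $T$ below.

For $k\geq1$ set
\[
\omega_k=\omega_0-\delta(1-2^{-k}),\qquad b_k=p(\omega_k),\qquad n_{k+1}=n_k^{10}.
\]
Let $\chi_k(r)=e^{-\Lambda_k/(r-b_k)}$ for $r>b_k$ and $\chi_k(r)=0$ otherwise, and put
\[
G_k(z)=\chi_k(|z|)\cos(n_k\arg z)\,\phi(|z|/c_1).
\]

\begin{lemma}
If $\Lambda_k$ is large enough, then
\begin{gather}
\|\chi_k\|_{C^2[0,1]}\leq n_k^{-4},\qquad\|G_k\|_{C^{k+2}}\leq n_k^{-3},\label{G1}\\
n_k\chi_k(r)/r\leq\chi_k'(r)/10\qquad(0<r\leq1),\label{G2}\\
\int|x|\chi_k'(Q_\omega)\,dx\leq\frac1{n_k}\int\chi_k'(Q_\omega)\,dx\qquad(|\omega-\omega_0|\leq2\delta).\label{G3}
\end{gather}
\end{lemma}

\pf As $\Lambda_k\to\infty$, $\chi_k\to0$ in $C^\infty[0,1]$, and $\chi_k'\geq\Lambda_k\chi_k$ there. This gives \eqref{G1} and \eqref{G2}. For $\Lambda_k\geq4$ we also have $(\log\chi_k')'\geq\Lambda_k/2$ on $(b_k,1]$. Let $\ell=1/(2n_k)$. Since $Q_\omega(\ell/2)-Q_\omega(\ell)\gtrsim\ell^2$, for $|x|\geq\ell$
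\[
\chi_k'(Q_\omega(x))\leq e^{-c\Lambda_k\ell^2}\chi_k'(Q_\omega(\ell/2))\leq\ell^{-1}e^{-c\Lambda_k\ell^2}\int\chi_k'(Q_\omega)\,dx.
\]
The left side vanishes for $|x|\geq x_0$, so \eqref{G3} follows. $\Box$\medskip

Fix such $\Lambda_k$ and define $G=\sum_kG_k$ and $H=F_0+G$. By \eqref{G1}, $H$ has the properties stated in theorem \ref{t1}, and $\|H\|_{C^3}\lesssim1$. It vanishes for $|z|\leq c_0$.

Let $u$ be the solution with data as in theorem \ref{t1}. By the implicit function theorem we can write
\[
u(t)=e^{i\theta(t)}\big(Q_{\omega(t)}+\eta(t)\big),
\]
with $\theta,\omega\in C^1$ and with \eqref{orth}, as long as
\begin{equation}\label{boot}
|\omega(t)-\omega_0|\leq2\delta,\qquad\|\eta(t)\|_{H^1}\leq\delta^{1/4}.
\end{equation}
At time zero, $|\omega(0)-\omega_0|+\|\eta(0)\|_{H^1\cap Y}\lesssim\epsilon$. Until \S5 we work on an interval $[0,T]$ on which \eqref{boot} holds.

With $\gamma=\theta'+1-\omega$, the equation for $\eta$ is
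\begin{equation}\label{eta}
i\eta_t=\mathcal M_\omega\eta+\gamma\eta+Z+R+S,
\end{equation}
where
\begin{gather*}
Z=\gamma Q_\omega-i\omega'\partial_\omega Q_\omega,\qquad S=e^{-i\theta}\nabla G(e^{i\theta}Q_\omega),\qquad R=\Phi(\eta)-\nabla^2F_0(Q_\omega)\eta,\\
\Phi(\eta)=e^{-i\theta}\big[\nabla H(e^{i\theta}(Q_\omega+\eta))-\nabla H(e^{i\theta}Q_\omega)\big].
\end{gather*}
The functions $S$, $R$, $\Phi(\eta)$ vanish for $|x|\geq x_0$, and $|R|\lesssim|\eta|^2+n_1^{-3}|\eta|$. In polar coordinates,
\begin{equation}\label{S}
S=\sum_{k,\pm}e^{\pm in_k\theta}B_k^\pm,\qquad B_k^\pm=\frac12\Big(\chi_k'(Q_\omega)\mp\frac{n_k\chi_k(Q_\omega)}{Q_\omega}\Big).
\end{equation}
We measure these sources by
\[
a_k(t)=\int\chi_k'(Q_{\omega(t)})\,dx,\qquad a(t)=\sum_ka_k(t).
\]
Note that $a_k\lesssim n_k^{-4}$, and that $a_k(t)>0$ exactly when $\omega(t)>\omega_k$. By \eqref{G2},
\begin{equation}\label{B}
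0.45\,\chi_k'(Q_\omega)\leq B_k^\pm\leq0.55\,\chi_k'(Q_\omega).
\end{equation}

Pair \eqref{eta} with $iQ_\omega$ and with $\partial_\omega Q_\omega$, and use \eqref{kernel} and the time derivative of \eqref{orth}. This gives a linear system for $(\omega',\gamma)$ with matrix $(Q_\omega,\partial_\omega Q_\omega)I+O(\|\eta\|_X)$. Hence
\begin{equation}\label{mod}
|\omega'|+|\gamma|\lesssim\|R+S\|_{L^1}\lesssim a+\delta^{1/4}\|\eta\|_X.
\end{equation}
If $\omega\leq\omega_k$, then $G_1,\dots,G_k$ vanish to infinite order at $e^{i\theta}Q_\omega(x)$ for every $x$. Since $R+S$ is $e^{-i\theta}\nabla G(u)$ plus a Taylor remainder of $\nabla F_0$, it follows that
\begin{equation}\label{modk}
|\omega'|\lesssim\|\eta\|_X^2+n_{k+1}^{-3}\qquad\text{when }\omega\leq\omega_k.
\end{equation}
When $\omega\leq\omega_0-\delta$ this holds for all $k$, so the last term can be dropped.

\begin{lemma}\label{local}
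For every weight of the form \eqref{weight}, $\|w\eta\|_{L_t^2X}\lesssim\epsilon+\|wa\|_{L_t^2}$.
\end{lemma}

\pf Apply lemma \ref{lin} to \eqref{eta} with $\mu=\omega-\omega_0+\gamma$, which is small by \eqref{boot} and \eqref{mod}. We have $\|Z+R+S\|_Y\lesssim a+\delta^{1/4}\|\eta\|_X$. The last term and the terms in \eqref{close} are absorbed. $\Box$

\section{The Duhamel term at the resonant frequencies}
The function $v=e^{i(\theta+t)}\eta$ solves
\begin{equation}\label{v}
iv_t+v_{xx}=g:=e^{i(\theta+t)}\big(S+Z+\Phi(\eta)\big),\qquad\|g\|_Y\lesssim a+\|\eta\|_X.
\end{equation}
The $k$-th source emits energy at a rate $\sim n_k^{1/2}a_k^2$, and the energy of $v$ is bounded. This suggests the following estimate.

\begin{theorem}\label{rad}
For all $k\geq1$, $\|a_k\|_{L^2[0,T]}\lesssim n_k^{-1/6}$.
\end{theorem}

\pf All norms in $t$ are taken over $[0,T]$. Put $\mathcal D=1+\|a\|_{L^2}$. By lemma \ref{local}, \eqref{mod} and \eqref{v},
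\[
\|\eta\|_{L_t^2X}+\|g\|_{L_t^2Y}+\|\omega'\|_{L^2}+\|\gamma\|_{L^2}\lesssim\mathcal D.
\]
Fix $k$, write $n=n_k$ and $J=[n/2,3n/2]$, and define the seminorm
\[
[f]=\Big\|\int_0^T\!\!\int e^{i\lambda t-i\sqrt\lambda\,x}f(t,x)\,dx\,dt\Big\|_{L_\lambda^2(J)}.
\]
For $f=g$ and $\lambda=\xi^2$, the double integral equals $i(e^{iT\xi^2}\hat v(T,\xi)-\hat v(0,\xi))$. Since $v$ is bounded in $H^1$,
\begin{equation}\label{top}
[g]\lesssim n^{-1/4}.
\end{equation}
We use three properties of the seminorm:
\begin{equation}\label{props}
[f]\lesssim\|f\|_{L_x^1L_t^2},\qquad[\partial_xf]\sim n^{1/2}[f],\qquad[f]\lesssim n^{1/4}\|f\|_{L_t^2L_x^1}.
\end{equation}
The third is for $f$ supported in $|x|\leq x_0$. The first follows from Minkowski's inequality and Plancherel's theorem, and the second is immediate. For the third, average $f$ in $x$ over intervals of length $n^{-1/2}$. This changes $[f]$ by a bounded factor. Then apply the first property and the Cauchy--Schwarz and Young inequalities.\medskip

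\noindent\emph{The terms $Z$ and $\Phi$.} By the first two properties, $[e^{i(\theta+t)}Z]\lesssim n^{-1/2}\mathcal D$. Let $M=n^{1/3}$. The function $\Phi(P_{\leq M}\eta)$ is also supported in $|x|\leq x_0$. Since $\|H\|_{C^3}\lesssim1$,
\[
|\Phi(\eta)-\Phi(P_{\leq M}\eta)|\lesssim|P_{>M}v|,\qquad|\partial_x\Phi(P_{\leq M}\eta)|\lesssim M\|\eta\|_X.
\]
By theorem \ref{smooth} and \eqref{props},
\[
[e^{i(\theta+t)}\Phi(\eta)]\lesssim(M^{-1/2}+Mn^{-1/2})\mathcal D\lesssim n^{-1/6}\mathcal D.
\]

\noindent\emph{The sources with $j\neq k$.} By \eqref{S}, $e^{i(\theta+t)}S=\sum_{j,\pm}g_j^\pm$, where
\[
g_j^\pm=e^{i\psi_j^\pm}B_j^\pm,\qquad\psi_j^\pm=t+(1\pm n_j)\theta.
\]
Because $\omega_0<10^{-3}$ and $\gamma$ is small,
\begin{equation}\label{phase}
|\partial_t\psi_j^\pm\pm n_j|=|1\pm n_j|\,|\omega+\gamma|\leq n_j/100.
\end{equation}
For $j>k$ we simply use $[g_j^\pm]\lesssim n^{1/4}\|a_j\|_{L^2}$. For $j<k$ we integrate by parts in $t$. We have $\|g_j^\pm\|_{L_x^1}\lesssim n_j^{-3}$ and $\|\partial_tg_j^\pm\|_{L_x^1}\lesssim n_ja_j+n_j^{-3}|\omega'|$, with $n_j\leq n^{1/10}$. Therefore
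\[
\sum_{j<k}[g_j^\pm]\lesssim n^{-1/2}+n^{-3/4}n^{1/10}\mathcal D\lesssim n^{-1/2}\mathcal D.
\]

\noindent\emph{The source with $j=k$.} Let $\alpha^\pm(t)=\int g_k^\pm\,dx$. By \eqref{G3} and \eqref{B}, $g_k^\pm=\alpha^\pm\delta_{x=0}+\partial_xf^\pm$, where $f^\pm$ is supported in $|x|\leq x_0$ and $\|f^\pm\|_{L_x^1}\leq a_k/n$. By \eqref{props}, $[\partial_xf^\pm]\lesssim n^{-1/4}\mathcal D$.

Put $\hat\alpha^\pm(\lambda)=\int_0^Te^{i\lambda t}\alpha^\pm dt$. By \eqref{B},
\[
\|\hat\alpha^+\|_{L^2(\R)}\geq0.45\sqrt{2\pi}\,\|a_k\|_{L^2}.
\]
By \eqref{phase}, $|\partial_t(e^{\pm int}\alpha^\pm)|\leq na_k/100+C|\omega'|$. Integrating by parts,
\[
\|\hat\alpha^\pm\|_{L^2(|\lambda\mp n|\geq n/2)}\leq0.02\sqrt{2\pi}\,\|a_k\|_{L^2}+Cn^{-1/2}\mathcal D.
\]
This controls $\hat\alpha^+$ outside $J$ and $\hat\alpha^-$ on $J$. Consequently
\[
[g_k^++g_k^-]\geq0.41\sqrt{2\pi}\,\|a_k\|_{L^2}-Cn^{-1/4}\mathcal D.
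\]

Comparing these estimates with \eqref{top},
\[
\|a_k\|_{L^2}\lesssim n_k^{-1/6}\mathcal D+n_k^{1/4}\sum_{j>k}\|a_j\|_{L^2}.
\]
Let $A=\sup_jn_j^{1/6}\|a_j\|_{L^2}$, which is finite since $a_j\lesssim n_j^{-4}$ and $T<\infty$. We have $\mathcal D\leq1+2n_1^{-1/6}A$ and $\sum_{j>k}\|a_j\|_{L^2}\leq2n_k^{-5/3}A$. Thus $A\lesssim1+n_1^{-1/6}A$, and $A\lesssim1$ because $n_1$ is large. $\Box$

\section{The case $d=m=1$}
Let $e(\omega)=\frac12\|Q_\omega\|_{H^1}^2+\int F_0(Q_\omega)\,dx$. Then $e'(\omega)=(1-\omega)(Q_\omega,\partial_\omega Q_\omega)\sim1$. Expand the energy about $Q_\omega$. The linear term is $(1-\omega)(Q_\omega,\eta)=0$, so
\begin{equation}\label{energy}
E(u)=e(\omega)+\tfrac12\|\eta\|_{H^1}^2+\mathcal R,
\end{equation}
\[
\mathcal R=\int F_0(Q_\omega+\eta)-F_0(Q_\omega)-\langle\nabla F_0(Q_\omega),\eta\rangle+G(u)\,dx.
\]
We always have $|\mathcal R|\leq\frac18\|\eta\|_{L^2}^2+Cn_1^{-3}$. As in \eqref{modk},
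\begin{equation}\label{remk}
|\mathcal R|\lesssim\|\eta\|_X^2+n_{k+1}^{-3}\qquad\text{when }\omega\leq\omega_k.
\end{equation}

\begin{lemma}
The bounds \eqref{boot} hold for all $t\geq0$.
\end{lemma}

\pf Suppose they hold on $[0,T]$. Since $E(u)=e(\omega_0)+O(\epsilon+n_1^{-3})$, \eqref{energy} gives $\|\eta\|_{H^1}^2\lesssim\delta$ and $\omega\leq\omega_0+\delta$. By lemma \ref{local} and theorem \ref{rad},
\begin{equation}\label{global}
\|\eta\|_{L_t^2X}\lesssim\epsilon+n_1^{-1/6}.
\end{equation}
When $\omega\leq\omega_0-\delta$ we have $|\omega'|\lesssim\|\eta\|_X^2$. Hence $\omega\geq\omega_0-\delta-C(\epsilon+n_1^{-1/6})^2\geq\omega_0-\frac32\delta$. Both bounds in \eqref{boot} are strictly improved, and a continuity argument applies. $\Box$\medskip

All the estimates above now hold with $T=\infty$. Each $a_k$ is Lipschitz and square integrable, so it tends to zero. As a function of $\omega$, $a_{k+1}$ is bounded below on $[\omega_k,\omega_0+2\delta]$. Since $\omega(0)>\omega_1$, the times
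\[
t_k=\max\{t\geq0:\omega(t)\geq\omega_k\},\qquad k\geq1,
\]
are well defined, finite and increasing, and $\omega(t_k)=\omega_k$. For $t\geq t_k$ we have $a_1=\dots=a_k=0$, so by theorem \ref{rad}
\begin{equation}\label{atail}
\|a\|_{L^2[t_k,\infty)}\lesssim n_{k+1}^{-1/6}.
\end{equation}

\begin{lemma}\label{tail}
Let $\rho_k=\|\eta\|_{L^2([t_k,\infty);X)}$. Then $\rho_k\lesssim n_k^{-1/6}$ for $k\geq2$.
\end{lemma}

\pf Suppose $\rho_k^2\leq\delta^22^{-k}$. This is true for $k=1$ by \eqref{global}. Integrating \eqref{modk} over $[t_k,t_{k+1}]$,
\[
\delta2^{-k-1}\lesssim\delta^22^{-k}+n_{k+1}^{-3}(t_{k+1}-t_k).
\]
Since $\delta$ is small and $n_1$ is large, $t_{k+1}-t_k\geq n_{k+1}$. Apply lemma \ref{local} with $t_*=t_k$ and $\tau=n_{k+1}$. The weight equals $1$ before $t_k$ and $n_{k+1}^{1/4}$ after $t_{k+1}$. Thus
\[
\rho_{k+1}\lesssim n_{k+1}^{-1/4}\big(\epsilon+\|a\|_{L^2[0,t_k]}\big)+\|a\|_{L^2[t_k,\infty)}\lesssim n_{k+1}^{-1/6}.
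\]
This implies $\rho_{k+1}^2\leq\delta^22^{-k-1}$, which closes the induction. $\Box$\medskip

\noindent\emph{Proof of theorem \ref{t1}:} By \eqref{eta}, $\eta_t$ is bounded in $H^{-1}$. Interpolating with the $H^1$ bound, $\|\eta(t)-\eta(t')\|_{L^\infty}\lesssim|t-t'|^{1/4}$. Therefore
\[
\sup_{t\geq t_k}\|\eta(t)\|_X\lesssim\rho_k^{1/3}\lesssim n_k^{-1/18}.
\]
Let $k$ be large and let $t\geq t_{k+1}$. By conservation of energy, \eqref{energy} and \eqref{remk},
\begin{equation}\label{gain}
\|v(t)\|_{H^1}^2-\|v(t_k)\|_{H^1}^2\geq2\big(e(\omega_k)-e(\omega_{k+1})\big)-Cn_k^{-1/9}\gtrsim\delta2^{-k}.
\end{equation}
Take $N=n_k^{1/8}$. The operator $(1-\partial_x^2)P_{\leq N}^2$ has norm $O(N^2)$ on $X$. By \eqref{v}, \eqref{atail} and lemma \ref{tail},
\begin{equation}\label{low}
\Big|\|P_{\leq N}v(t)\|_{H^1}^2-\|P_{\leq N}v(t_k)\|_{H^1}^2\Big|\lesssim N^2\int_{t_k}^\infty\|\eta\|_X\|g\|_Y\,dt'\lesssim n_k^{-1/12}.
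\end{equation}
For large $k$ this is much smaller than $\delta2^{-k}$. Subtracting \eqref{low} from \eqref{gain},
\[
\int_{|\xi|\geq N}\langle\xi\rangle^2|\hat v(t,\xi)|^2d\xi\gtrsim\delta2^{-k}.
\]
Thus $\|\eta(t)\|_{H^s}^2\gtrsim\delta2^{-k}n_k^{(s-1)/4}$ for all $t\geq t_{k+1}$. For $s>1$ the right side tends to infinity with $k$, while $Q_\omega$ stays bounded in $H^s$. $\Box$

\section{A radiating field outside a ball}
We turn to theorem \ref{t2}. Apart from $\phi$, the notation of \S\S2--5 is no longer in force. Write $r=|x|$.

Since the equation is to be autonomous, we encode time by a curve in a compact cylinder. Let $\mathcal C=[-1,1]\times(\R/2\pi\mathbf Z)$, with coordinates $(a,\theta)$, and let
\[
D=\partial_\theta-\lambda(a)\partial_a,
\]
where $\lambda(a)=a^2e^{-1/a}$ for $a>0$ and $\lambda(a)=0$ for $a\leq0$. Then $t\mapsto(1/\log t,t)$, $t\geq e$, is an integral curve of $D$. Where $a>0$ we also use the coordinate $t=e^{1/a}$, in which $D=\partial_\theta+\partial_t$ and $\partial_a=-(\log t)^2t\partial_t$.

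Call a function of $(t,\theta,x)$ \emph{flat} if it and all its derivatives by $t\partial_t$, $\partial_\theta$, $\partial_x$ are $O((\log t)^{-K})$ for every $K$, locally uniformly in $x$. A flat function, extended by zero to $a\leq0$, is smooth on the cylinder. Call a field \emph{symmetric} if it consists of radial components and of blocks of the form $xf(r)$.

\begin{proposition}\label{p1}
There is a smooth symmetric field $U^0:\mathcal C\times\R^d\to\C^{d+4}$ such that, with $N^0=(iD+\Delta)U^0$:
\begin{enumerate}
\item $N^0=0$ for $r\geq2$.
\item $\int\langle N^0,iU^0\rangle dx$ and $\int\langle N^0,DU^0\rangle dx$ belong to $D(C^\infty(\mathcal C))$.
\item The modulus of the first component is a positive, strictly decreasing function $q(r)$. For some $a_0\in(0,\frac12)$, the map $(\vartheta,a,\theta,x)\mapsto e^{i\vartheta}U^0$, $\vartheta\in\R/2\pi\mathbf Z$, is an embedding on $|a|\leq a_0$, $r\leq6$.
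\item The function $u^0(t,x)=U^0(1/\log t,t,x)$ lies in $C^\infty([e,\infty);\mathcal S)$, and $\|u^0(t)\|_{H^s}/h(t)\to\infty$ for every $s>1$.
\end{enumerate}
\end{proposition}

\pf Let $\zeta=1-\phi(r)$ and $\nu=\frac d2-1$.\medskip

\noindent\emph{Localized components.} Let $\kappa_\mu(r)=r^{-\nu}K_\nu(\sqrt\mu\,r)$, the exponentially decaying solution of $\Delta\kappa=\mu\kappa$ on $r>0$. Choose positive smooth radial functions $q,q_1,q_2$ that equal $\kappa_1,-\kappa_1'/r,\kappa_2$ for $r\geq1$, with $q'<0$ for $r>0$. The first $d+2$ components are
\begin{equation}\label{base}
e^{i\theta}q,\qquad e^{i\theta}xq_1,\qquad e^{2i\theta}q_2.
\end{equation}

The next component records $a$. Let $\varpi(\sigma)=\int_0^1\sigma^{y-1}\Gamma(y)^{-1}dy$. This function is integrable on $(0,1)$ and bounded on $[1,\infty)$, and
\[
\int_0^\infty e^{-\sigma t}\varpi(\sigma)\,d\sigma=\int_0^1t^{-y}dy=\frac{1-t^{-1}}{\log t}.
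\]
Since $\kappa_{1+i\sigma}-\kappa_1=O(\sigma e^{-r/2})$ for $r\geq1$, with all derivatives, the function
\[
c(t,r)=\int_0^1e^{-\sigma t}\kappa_{1+i\sigma}(r)\varpi(\sigma)\,d\sigma-\frac{\kappa_1(r)}{\log t}
\]
and its derivatives by $t\partial_t$, $\partial_r$ are $O(t^{-1}e^{-r/2})$. So $\zeta c$ is flat. We take the component $e^{i\theta}(aq+\zeta c)$.

These $d+3$ components satisfy 1. They satisfy 2 because, for a smooth field $U$ that decays rapidly in $x$,
\begin{equation}\label{ids}
\int\langle(iD+\Delta)U,iU\rangle dx=\tfrac12D\!\int|U|^2dx,\quad\int\langle(iD+\Delta)U,DU\rangle dx=-\tfrac12D\!\int|\nabla U|^2dx.
\end{equation}
After multiplication by $e^{i\vartheta}$, the components \eqref{base} determine $\vartheta+\theta$, $x$ and $\vartheta+2\theta$, with injective differential. Also $\partial_a\mathrm{Re}(aq+\zeta c)>0$ for small $|a|$ and $r\leq6$. This proves 3.\medskip

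\noindent\emph{The radiating component.} For $k\geq1$ let
\begin{gather*}
T_k=8^k,\qquad L_k=\sqrt k+\log h(T_{k+2}),\\
n_k=k+\big\lceil e^{\sqrt{kL_k}}\big\rceil,\qquad\epsilon_k^2=e^{-\sqrt k}\,T_k^{-1}n_k^{-3/2}.
\end{gather*}
The integers $n_k$ increase strictly. Since $L_k=o(k)$,
\begin{equation}\label{par}
n_k=T_k^{o(1)},\qquad L_k=o(\log n_k).
\end{equation}

By the asymptotics of the Hankel function $H_\nu^{(1)}$, the equation $\Delta y+\tau y=0$ has, for $r,\tau\geq1$, a solution
\[
y_\tau(r)=r^{-(d-1)/2}e^{i\sqrt\tau r}b(\sqrt\tau r),
\]
with $b(\infty)=1$ and $|b^{(l)}(\varrho)|\lesssim\varrho^{-l}$. Its Wronskian is $r^{d-1}\mathrm{Im}(\bar y_\tau\partial_ry_\tau)=\sqrt\tau$. Fix a nonzero $A\in C_0^\infty(1,2)$, written as $A(t)=\int e^{-i\sigma t}\hat A(\sigma)d\sigma$. Define
\[
B_k(t,r)=\epsilon_k\int e^{-i\sigma t}\,y_{n_k+\sigma}(r)\,T_k\hat A(T_k\sigma)\,\phi(8\sigma)\,d\sigma.
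\]
Then $\Phi_k=e^{-in_kt}B_k$ solves the free Schr\"odinger equation for $r\geq1$, $t\in\R$.

For $1\leq r\leq r_0$, $B_k$ is the convolution in time of $\epsilon_kA(t/T_k)$ with a Schwartz kernel. Each $r$ derivative of this kernel costs $n_k^{1/2}$. Thus, for every $K$ and $r_0$,
\begin{equation}\label{Bk}
|\partial_t^l\partial_x^\alpha B_k|\lesssim\epsilon_kn_k^{|\alpha|/2}T_k^{-l}\big(1+\mathrm{dist}(t,[T_k,2T_k])\big)^{-K}.
\end{equation}
The intervals $I_k=(T_k/2,3T_k)$ are disjoint, and outside $I_k$ the right side is $O((T_k+|t|)^{-K})$ for every $K$. The last component of $U^0$ is
\[
W=\zeta\sum_ke^{-in_k\theta}B_k(t,r).
\]
By \eqref{par} and \eqref{Bk}, $W$ and its derivatives by $t\partial_t,\partial_\theta,\partial_x$ are $O(t^{-1/3})$. So $W$ is flat. Also $(iD+\Delta)W=[\Delta,\zeta]\sum_ke^{-in_k\theta}B_k$, which gives 1.

The contribution of $W$ to either integral in 2 has the form
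\[
P(t,\theta)=\mathrm{Re}\sum_{j,k}e^{-i(n_j-n_k)\theta}p_{jk}(t).
\]
The commutator costs $n_k^{1/2}$ and $D$ costs $n_k$. Hence, by \eqref{Bk},
\[
|\partial_t^lp_{kk}|\lesssim e^{-\sqrt k}\,T_k^{-1-l}\big(1+\mathrm{dist}(t,[T_k,2T_k])\big)^{-K}.
\]
For $j\neq k$, $p_{jk}$ and its derivatives are $O((t+T_j+T_k)^{-K})$. Since $\sum_{T_k\gtrsim t}e^{-\sqrt k}=O((\log t)^{-K})$, the function $-\int_0^\infty P(t+t',\theta+t')\,dt'$ is flat. Applying $D$ to it gives $P$, and 2 follows.\medskip

\noindent\emph{Growth.} Along the curve $(1/\log t,t)$, $W$ becomes $w=\sum_kw_k$, where $w_k=\zeta\Phi_k$. We have $(i\partial_t+\Delta)w_k=g_k:=[\Delta,\zeta]\Phi_k$. Integration by parts in $\sigma$ shows that $w_k(t)$ is Schwartz. It also shows that $w_k(t)\to0$ in $L^2$ as $t\to-\infty$, because the phase then has derivative $|t|+r/(2\sqrt{n_k+\sigma})$. Thus
\[
w_k(t)=-i\int_{-\infty}^te^{i(t-t')\Delta}g_k(t')\,dt'.
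\]
With \eqref{Bk}, this shows that $\sum_kw_k$ converges in $C^\infty([e,\infty);\mathcal S)$. Let $f_k=-i\int_\R e^{-it'\Delta}g_k(t')\,dt'$. Then, in $L^2$,
\begin{equation}\label{inout}
w_k(t)=O(T_k^{-K})\ \ (t\leq T_k/2),\qquad w_k(t)=e^{it\Delta}f_k+O(t^{-K})\ \ (t\geq3T_k).
\end{equation}

Because of the factor $\phi(8\sigma)$, $\hat f_k$ is supported where $\big||\xi|^2-n_k\big|\leq\frac14$. In particular the $f_k$ are orthogonal. Integrate the identity $\partial_t\|w_k\|_{L^2}^2=2\int\nabla(\zeta^2)\cdot\mathrm{Im}(\bar\Phi_k\nabla\Phi_k)\,dx$ over $t\in\R$. Plancherel's theorem and the Wronskian give, for large $k$,
\[
\|f_k\|_{L^2}^2\sim\epsilon_k^2T_kn_k^{1/2}=e^{-\sqrt k}n_k^{-1}=T_k^{-o(1)}.
\]

Let $3T_j\leq t<3T_{j+1}$, and pair $w(t)$ with $e^{it\Delta}f_j$. By \eqref{inout} and orthogonality, the terms $k\neq j+1$ contribute $\|f_j\|_{L^2}^2+O(t^{-K})$. The term $k=j+1$ is at most
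\[
\int_{-\infty}^t\!\int|g_{j+1}(t')|\,|e^{it'\Delta}f_j|\,dx\,dt'=O(t^{-K}).
\]
Indeed, $g_{j+1}$ is negligible for $t'\leq4T_j$. For $t'\geq4T_j$, $e^{it'\Delta}f_j$ is negligible in $L^2(r\leq2)$ by \eqref{inout} and \eqref{Bk}. It follows that
\[
\|w(t)\|_{H^s}^2\gtrsim n_j^s\|f_j\|_{L^2}^2\gtrsim n_j^{s-1}e^{-L_j}.
\]
Since $h(t)\leq e^{L_j}$, \eqref{par} gives 4. $\Box$

\section{The case of a phase invariant system}
If $N=\nabla F(U)$ with $F$ phase invariant, then $\langle N,iU\rangle=0$ and $\langle N,dU\rangle=d(F(U))$. We now arrange these two necessary conditions. The exterior derivative is taken in all the variables $(a,\theta,x)$.

\begin{proposition}\label{p2}
One can append to $U^0$ smooth components supported in $r\leq4$, whose number depends only on $d$, with the following property. For $|a|\leq\frac12$, the resulting field $U$ and $N=(iD+\Delta)U$ satisfy
\begin{equation}\label{compat}
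\langle N,iU\rangle=0,\qquad\langle N,dU\rangle=dV,
\end{equation}
where $V$ is smooth and vanishes for $r\geq4$.
\end{proposition}

\pf Both expressions in \eqref{compat} are sums over components. Write $\equiv$ for equality modulo differentials of smooth functions supported in $r\leq4$. We use two elementary facts, which hold with smooth dependence on $(a,\theta)$. A smooth vector field $xf(r)$ supported in a ball is the gradient of a radial function supported in that ball. A smooth radial $f$ with $\int f\,dx=0$, supported in a ball, is the divergence of such a vector field, namely $x\int_0^1\sigma^{d-1}f(\sigma x)\,d\sigma$.

Fix a smooth real radial $\beta$ supported in $r\leq1$, with $\int\beta^2dx=1$. For $l=2,3$ fix a radial cutoff $\beta_l$ equal to $1$ for $r\leq l$ and supported in $r\leq l+1$. Below, $C_1,C_2,C_3$ are large constants.\medskip

\noindent\emph{Step 1.} Let $S=\langle N^0,iU^0\rangle$. By proposition \ref{p1}, $\int S\,dx=DM$ for some $M\in C^\infty(\mathcal C)$. Put $\rho=C_1-2M\beta^2>0$. By the two facts, there is a radial $\psi$ supported in $r\leq2$ with
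\[
\mathrm{div}(\rho\nabla\psi)=\beta^2DM-S.
\]
Append $z=\beta_2\sqrt\rho\,e^{i\psi}$. Then
\[
\langle(iD+\Delta)z,iz\rangle=\tfrac12D|z|^2+\mathrm{div}(|z|^2\nabla\psi)=-S.
\]
The first identity in \eqref{compat} now holds. Each block appended below contributes zero to it.\medskip

\noindent\emph{Step 2.} By symmetry, the $dx$ part of $\langle N,dU\rangle$ is a radial gradient. So $\langle N,dU\rangle\equiv\alpha=\alpha_a\,da+\alpha_\theta\,d\theta$, with radial coefficients supported in $r\leq3$. Let $\bar\alpha=\int\alpha\,dx$, a one form on $\mathcal C$. By proposition \ref{p1}, and by \eqref{ids} applied to $z$, $\bar\alpha(D)=DE_1$ for some smooth $E_1$. Choose $E_2$ with $\partial_aE_2=\bar\alpha_a$, and let $v=E_2-E_1$. The form $\bar\alpha-dE_2$ is a multiple of $d\theta$, and evaluating it on $D$ gives
\[
\bar\alpha=dE_2-(Dv)\,d\theta.
\]
Append the pair
\[
p=\beta\big(\sqrt{C_2+v}\,e^{i\theta},\ \sqrt{C_2-v}\,e^{-i\theta}\big).
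\]
We have $D|p|^2=0$, and the phases do not depend on $x$. Hence $\langle(iD+\Delta)p,ip\rangle=0$. A direct computation gives
\[
\langle(iD+\Delta)p,dp\rangle=\beta^2\big((Dv)\,d\theta-dv\big)-v\,d(\beta^2)+2C_2\Delta\beta\,d\beta\equiv\beta^2(Dv)\,d\theta.
\]
After adding this to $\alpha$, we have $\int\alpha\,dx=dE_2$.\medskip

\noindent\emph{Step 3.} Subtracting $d(E_2\beta^2)$,
\[
\langle N,dU\rangle\equiv(\alpha-\beta^2dE_2)-E_2\,d(\beta^2).
\]
The two coefficients of $\alpha-\beta^2dE_2$ have integral zero in $x$, so they are divergences. Let $y^\mu$ run over the coordinates $a,\theta,x_1,\dots,x_d$, and let $j,l$ be spatial indices. Summing over repeated indices, we obtain
\begin{equation}\label{tensor}
\langle N,dU\rangle\equiv\partial_j\gamma_{j\mu}\,dy^\mu
\end{equation}
for a smooth symmetric tensor $\gamma$ supported in $r\leq3$, with $\gamma_{jl}=-E_2\beta^2\delta_{jl}$.

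Cut $\gamma$ off outside $|a|\leq\frac12$ and regard it as a tensor on a large flat torus of dimension $d+2$. Then $C_3\delta_{\mu\mu'}-\gamma_{\mu\mu'}$ is a Riemannian metric. By Nash's theorem \cite{Nash}, it is induced by a smooth map $Y$ into a Euclidean space whose dimension depends only on $d$. Replacing each coordinate of $Y$ by its cosine and sine preserves the metric and makes $|Y|$ constant.

Append the real valued block $Z=\beta_3Y$. Then $\langle(iD+\Delta)Z,iZ\rangle=\frac12D|Z|^2=0$, and for $|a|\leq\frac12$
\begin{align*}
\langle(iD+\Delta)Z,dZ\rangle&=\partial_j\langle\partial_jZ,\partial_\mu Z\rangle\,dy^\mu-\tfrac12d|\nabla Z|^2\\
&\equiv-\partial_j\gamma_{j\mu}\,dy^\mu+C_3\,d(\beta_3^2)+|Y|^2\partial_j(\partial_j\beta_3\,\partial_l\beta_3)\,dx^l.
\end{align*}
The last term is a radial field that depends only on $x$, so it is exact. Adding this to \eqref{tensor} gives the second identity in \eqref{compat}. $\Box$\medskip

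\noindent\emph{Proof of theorem \ref{t2}:} By proposition \ref{p1}, $\Psi=e^{i\vartheta}U$ embeds the set $\{|a|<a_0,\ r<6\}$ as a submanifold $\Sigma\subset\C^m$. By \eqref{compat}, $\langle e^{i\vartheta}N,d\Psi\rangle=dV$ on $\Sigma$, including in the $\vartheta$ direction. On a tubular neighborhood $\mathcal O$ of $\Sigma$ define
\[
\tilde F(\Psi(y)+\xi)=V(y)+\langle e^{i\vartheta}N(y),\xi\rangle,\qquad\xi\perp T_{\Psi(y)}\Sigma.
\]
The tangential and normal parts of $\nabla\tilde F$ on $\Sigma$ both agree with those of $e^{i\vartheta}N$. So $\nabla\tilde F=e^{i\vartheta}N$ on $\Sigma$. Moreover, $\tilde F$ vanishes near every point of $\Sigma$ with $r>4$.

Choose $\chi\in C_0^\infty(\mathcal O\cap\{|z_1|>q(5)\})$ equal to $1$ near the compact set $\Psi(\{|a|\leq a_0/2,\ r\leq4\})$. Then
\begin{equation}\label{final}
\nabla(\chi\tilde F)(e^{i\vartheta}U)=e^{i\vartheta}N\qquad\text{for }|a|\leq a_0/2,\ x\in\R^d.
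\end{equation}
For $r\leq4$ this is what we just proved. For $4<r<6$ both sides vanish. For $r\geq6$ they vanish as well, because the first component of $U$ has modulus less than $q(5)$.

Let $F$ be the average of $\chi\tilde F$ over phase rotations. Then $F\in C_0^\infty(\C^m\setminus\{0\})$ is phase invariant, and \eqref{final} still holds with $F$ in place of $\chi\tilde F$. Since $(1/\log t,t)$ is an integral curve of $D$, the function
\[
u(t,x)=U(1/\log t,t,x)
\]
solves $iu_t+\Delta u=\nabla F(u)$ for $t\geq t_0=e^{2/a_0}$. It is smooth in $t$ with values in $\mathcal S$. As $|F(z)|\lesssim|z|^2$, conservation of mass and energy bounds it in $H^1$. By proposition \ref{p1}, $\|u(t)\|_{H^s}/h(t)\to\infty$ for every $s>1$. Because $h$ is nondecreasing, $u(t+t_0)$ is the required solution. $\Box$

\end{document}
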